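\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}[thm]{Question}
\newtheorem{defin}[thm]{Definition}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\G{{\mathcal G}}
\def\del{{\partial}}
\def\lk{{\mathrm{lk}}}
\def\inte{{\mathrm{int}\,}}

\begin{document}

\title{On minimal diagrams of knots with unknotting number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Kohn's conjecture that a knot with unknotting number one has an unknotting crossing in some minimal diagram. In fact, the number of extra crossings needed to display an unknotting crossing can be arbitrarily large. The proof uses the signature and hyperbolic Dehn filling to locate long twist regions in any efficient diagram, and then counts the remaining crossings by means of linking numbers in a spatial graph.
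\end{abstract}
\maketitle

\section{Introduction.}

A crossing in a knot diagram is an {\em unknotting crossing} if changing it produces the unknot. A non-trivial knot $K$ has unknotting number one, $u(K)=1$, if some diagram of it contains such a crossing. The definition gives no hint of which diagram to examine. Kohn proposed that the smallest ones suffice \cite[Conjecture 12]{Kohn}. Write $c(\cdot)$ for the crossing number of a knot or a diagram.

\begin{conj}\label{conj: Kohn}
If $u(K)=1$, then some diagram of $K$ with $c(K)$ crossings contains an unknotting crossing.
\end{conj}

This was confirmed for two-bridge knots \cite{KM,Kohn}, for alternating large algebraic knots by Gordon and Luecke \cite{GL}, and for alternating 3-braid knots by Greene \cite{Greene}. McCoy then used Greene's obstruction to prove it for all alternating knots \cite{McCoy}.

Beyond alternating knots there were grounds for doubt, as Greene noted. Bleiler and Nakanishi showed that a minimal diagram need not realize an unknotting number of two \cite{Bleiler,Nakanishi}. Stoimenow found knots with unknotting number one for which some, but not all, minimal diagrams lack an unknotting crossing \cite{Stoim}. The Bernhard--Jablan conjecture extends Conjecture \ref{conj: Kohn}: it asserts that some crossing change in some minimal diagram always lowers the unknotting number. Brittenham and Hermiller refuted it by showing that it fails for one of four particular knots \cite{BH}; Lee takes up the question of which one in \cite{Lee}.

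We show that Conjecture \ref{conj: Kohn} is false, and that allowing a fixed number of additional crossings does not repair it.

\begin{thm}\label{thm: main}
For every $d \geq 0$, there exists a knot $K$ with $u(K)=1$ such that no diagram of $K$ with at most $c(K)+d$ crossings contains an unknotting crossing.
\end{thm}

\noindent In particular, Conjecture \ref{conj: Kohn} has infinitely many counterexamples, and hence so does the Bernhard--Jablan conjecture (cf.\ \cite[Section 4]{BH}).

\subsection{Methodology.}
Picture a horizontal disc, pierced once by an unknot $U$, with much of $U$ lying above it and much below. Pull a loop of $U$ around the rim of the disc, so that it lassoes the piercing strand. The resulting knot is unknotted by a crossing change between the lasso and that strand. To display this crossing, we must bring the two together in the projection. This is wasteful if the rim is short and the piercing point is far from it, where distance is measured in crossings. Our task is to construct $U$ so that no way of redrawing it avoids the waste.

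Smoothing an unknotting crossing gives a two-component link. A theorem of Gordon and Luecke \cite{GL} lets us identify one component $A$, up to a connected summand, and the problem becomes one of bounding $c(A)$ from below with great accuracy. We build many long twist regions into $A$, and prove in Theorem \ref{t: criterion} that they can be located in every diagram of nearly minimal size. They then act as the vertices of a spatial graph, and linking numbers between cycles of this graph supply the bound.

Several ingredients have precedents. Estimating the signature through subsurfaces of a Seifert surface is a familiar technique (see e.g.\ \cite{BDL}), as is encircling twist regions to obtain a hyperbolic link \cite{Adams}. Baker and Motegi study the growth rate of the crossing number under twisting \cite{BM}, whereas we need control of the constant term. De Mesmay, Schaefer, and Sedgwick use linking numbers to encode a graph drawing problem in the crossing number of a link \cite{dMSS}. The lasso is made from a tangle which Krebes showed does not occur in the unknot \cite{Krebes}.

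\subsection{Organization.}
Section \ref{s: background} collects some facts about twist regions, and Section \ref{s: criterion} proves Theorem \ref{t: criterion}. Section \ref{s: graph} is combinatorial and independent of these two; it explains how a point can be held far from a short rim. Section \ref{s: knots} constructs the knots and examines their unknotting crossings. Section \ref{s: lower} bounds $c(A)$ and deduces Theorem \ref{thm: main}. Section \ref{s: conc} closes with two questions.

\section{Twist regions and the signature.}\label{s: background}

Knots are oriented, diagrams lie in $S^2$, and smoothings respect orientations. Positive knots have negative signature $\sigma$. We write $g(K)$ for the genus and $\Sigma(K)$ for the branched double-cover.

\subsection{An additive bound.}
For an odd prime $p$, set
\[ \mu_p(K) = 2g(K) + \dim H_1(\Sigma(K);\Z/p). \]
This is additive under connected sum, and $\mu_p(K) \geq |\sigma(K)|$.

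\begin{lem}\label{l: mu}
Every diagram $D$ of $K$ satisfies $c(D) \geq \mu_p(K)$.
\end{lem}

\begin{proof}
If $D$ has $s$ Seifert circles, then $2g(K) \leq c(D)-s+1$. Also, $K$ is a closed $s$-braid \cite{Yamada}, so $\Sigma(K)$ has Heegaard genus at most $s-1$.
\end{proof}

\subsection{Marked diagrams.}
By a {\em twist region} we always mean a row of positive crossings between two strands oriented in the same direction, that is, a positive 2-braid. A {\em marked diagram} is a knot diagram $k$ with some of its positive crossings marked. For odd $m \geq 1$, let $k_m$ be the result of replacing each marked crossing by a twist region of length $m$.

\begin{lem}\label{l: twist}
Suppose that $k$ has $r$ marked and $r'$ unmarked crossings. Then $-\sigma(k_m) \geq rm-2r-r'$. If $r'=0$ and $p$ divides $m$, then $\mu_p(k_m) \geq rm$.
\end{lem}

\begin{proof}
Seifert's algorithm gives a surface with $b_1 \leq rm+r'$. The bigons in the twist regions span a subspace of dimension $r(m-1)$ on which the symmetrized Seifert form is negative definite. This gives the first claim.

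If $r'=0$, then the diagram is positive, so $2g(k_m)=rm-s+1$, where $s$ counts its Seifert circles \cite{Cromwell}. A twist region of length divisible by $p$ returns any pair of Fox $p$-colors to their original positions. Hence every assignment of colors to the Seifert circles, away from the twist regions, extends to a coloring. The space of colorings thus has dimension at least $s$, so $\dim H_1(\Sigma(k_m);\Z/p) \geq s-1$.
\end{proof}

Conversely, a signature close to the crossing number forces long twist regions.

\begin{lem}\label{l: finite}
For each $b$, there is a finite set of marked diagrams with the following property. Every knot diagram $D$ with $c(D)+\sigma(D) \leq b$ arises from one of them by replacing the marked crossings by twist regions of various odd lengths.
\end{lem}

\begin{proof}
Here {\em bounded} means bounded in terms of $b$. Let $D$ have $s$ Seifert circles, and let $b_+$ be the positive index of the symmetrized Seifert form on its Seifert surface. Then $2b_+ = c(D)-s+1+\sigma(D)$, so both $s$ and $b_+$ are bounded. A subsurface made from some of the discs and bands has positive index at most $b_+$. Two discs joined by $j$ negative bands have positive index $j-1$, so the number of negative crossings is bounded.

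Travel around a Seifert circle, labeling each crossing by the other circle it meets. Two labels on the same side of our circle cannot interleave, by planarity. Suppose that two labels on opposite sides alternate $6j+1$ times at positive crossings. These three discs and $2(6j+1)$ bands form the standard surface for $T(3,6j+1)$. It has $b_1=12j$ and signature $-8j$ \cite{Murasugi}, hence positive index $2j$. So $j$ is bounded, and therefore the label changes a bounded number of times along each circle.

The crossings joining two given circles cut the annulus between them into rectangles. Such a rectangle is a bigon of $D$ unless the label changes along one of its sides. Thus all but boundedly many rectangles are bigons between positive crossings, and the Lemma follows.
\end{proof}

\section{Recognizing long twist regions.}\label{s: criterion}

\subsection{The statement.}
Let $k$ be a marked diagram with marked crossings $1,\dots,r$. Just before crossing $i$, place a small disc $\Delta_i$ which the two strands meet once each, in the same direction. Then $k_m$ arises from $k$ by twisting along these discs.

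For $I \subset \{1,\dots,r\}$, form a spatial graph $\G_I$ from $k_m$ as follows: for each $i \in I$, shrink an arc of $\Delta_i$ joining the two strands to a vertex $i$. When $I$ contains all the marked crossings we write $\G$; this graph does not depend on $m$. A {\em cycle} is a closed path which repeats no edge. The knot visits each vertex $i$ twice, and these visits cut it into two oriented {\em halves}.

\begin{defin}\label{d: rigid}
A {\em splitting} of $\G_I$ at $i$ is a choice of a non-vertex point on each half, dividing that half into an initial and a final segment, such that
\begin{enumerate}
\item no vertex besides $i$ lies on both an initial and a final segment; and
\item among cycles avoiding $i$, those in the union of the initial segments have linking number zero with those in the union of the final segments.
\end{enumerate}
The vertex $i$ is {\em rigid} if, for every splitting at $i$, one of these two unions contains no vertex besides $i$.
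\end{defin}

\begin{thm}\label{t: criterion}
Let $z \in I_0 \subset I$, with $|I| \geq 3$. Suppose that
\begin{enumerate}
\item[(i)] each $i \in I$ lies on an unknotted simple cycle of $\G$ which passes through $\Delta_i$ from one side to the other;
\item[(ii)] no sphere meeting $\G$ transversely in two points separates two vertices of $I$; and
\item[(iii)] each $i \in I_0$ is rigid in $\G_I$, for every $m$.
\end{enumerate}
Given $b$, the following holds for all sufficiently large odd $m$. Let $J$ be any knot, and let $D$ be a diagram of $k_m \# J$ with $c(D) \leq rm+b$. Then $D$ has distinct crossings $x_i$, $i \in I_0$, which it visits in the same cyclic order as $k_m$ visits the vertices $i \in I_0$, and which have the following properties.

Let $L$ be obtained from $k_m$ by smoothing one crossing in region $z$, and $L'$ from $D$ by smoothing $x_z$. Regard them as graphs with vertices $i$ and $x_i$, respectively, for $i \in I_0 - \{z\}$. Then corresponding pairs of disjoint cycles in $L$ and $L'$ have equal linking numbers. Moreover, the connected sum of the two components of $L'$ is the connected sum of $J$ and the two components of $L$.
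\end{thm}

\subsection{The torus decomposition.}\label{ss: JSJ}
We begin with some remarks valid for any marked diagram. Let $X$ be the exterior of $k \cup \del\Delta_1 \cup \dots \cup \del\Delta_r$. It is irreducible, since each $\del\Delta_i$ links $k$. The pair of pants $\Delta_i \cap X$ is incompressible, since its essential curves are parallel to its boundary and link $k$ once or twice.

Isotope the JSJ tori of $X$ to meet these surfaces minimally. They cut $\Delta_i \cap X$ into a pair of pants $P_i$ and some annuli, each of which is vertical in a Seifert piece. Fibrations do not match across a JSJ torus, so there is at most one annulus at each boundary curve. Let $Y_i$ be the piece containing $P_i$. If $Y_i$ is Seifert fibered, then $P_i$ is horizontal in it.

Let $Z_i$ and $V_i$ be the components of $S^3 - \inte Y_i$ containing $\del\Delta_i$ and $k$, respectively. They are distinct, as the curves of $\del P_i$ on their boundaries have different linking numbers with $k$. Trim $\Delta_i$ by discarding its part in $Z_i$. Then the following hold.

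\begin{enumerate}
\item[(a)] $N_i = S^3-\inte Z_i$ is a solid torus with meridian disc $\Delta_i$, and it contains every $\Delta_j$. Any two of the $Z_i$ are equal or disjoint.
\item[(b)] $V_i$ is a solid torus. If $Y_j=Y_i$, then $\Delta_j$ meets $V_i$ in two meridian discs, each meeting $k$ once. Otherwise $\Delta_j \subset V_i$.
\item[(c)] If $Y_i$ is Seifert fibered, then $\del Y_i = \del Z_i \cup \del V_i$.
\end{enumerate}

\noindent Indeed, $N_i$ and $V_i$ are solid tori because their boundaries compress. For (a), any curve of $\Delta_j$ on $\del Z_i$ links $k$ twice, so it is the trimmed boundary of $\Delta_j$, and then $Z_j=Z_i$. For (b), a vertical annulus with meridional boundary cannot lie in $Y_i$, since $P_i$ would be horizontal. For (c), a horizontal surface meets every boundary torus.

Now insert $t_j$ positive full twists at each $\Delta_j$. This amounts to regluing each $Z_i$ by a power of the Dehn twist along $\del\Delta_i$, with exponent the sum of the $t_j$ for which $Z_j=Z_i$. Properties (a)--(c) persist. If $Z_i$ is a non-trivial knot exterior, then its boundary stays incompressible in it. If it is a solid torus, then we perform a Dehn filling of $Y_i$ whose slope leaves every finite set as all $t_j \to \infty$. For large $t_j$, a Seifert fibered $Y_i$ thereby acquires a second exceptional fiber and retains incompressible boundary. Thurston's Dehn filling theorem \cite{Thurston} therefore gives the following.

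\begin{enumerate}
\item[(d)] Suppose all the $t_j$ are large. Apart from finitely many fixed manifolds, the hyperbolic JSJ pieces of the twisted knot's exterior are the hyperbolic $Y_i$, filled by those adjacent $Z_j$ which are solid tori. The cores of these solid tori are geodesics whose lengths tend to zero. All other primitive closed geodesics have length bounded away from zero.
\end{enumerate}

\subsection{Proof of Theorem \ref{t: criterion}.}
We proceed in four steps.

{\em 1. The discs indexed by $I$ share a hyperbolic piece.} Let $i \in I$. By (a), $\G \subset N_i$. The cycle in (i) meets a meridian disc of $N_i$ once, so it has the core of $N_i$ as a summand. Hence $N_i$ is unknotted, and $Z_i$ is a solid torus. The meridian discs in (b) cut $V_i$ into balls, each of whose boundaries meets $\G$ twice. These balls miss the vertex $i$ and contain every vertex $j$ with $Y_j \neq Y_i$. By (ii), the pieces $Y_i$, $i \in I$, all coincide. Call this piece $Y$, and write $V$ for $V_i$.

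Observe that a meridian disc of $N_i$ which meets the knot twice and misses all $\Delta_j$, $j \in I$, determines a splitting at $i$, because together with $\Delta_i$ it cuts $N_i$ into two balls. Suppose that $Z_j=Z_i$ for some $i \in I_0$ and $j \in I-\{i\}$. Then one of the two push-offs of $\Delta_j$ gives a splitting at $i$ which separates $j$ from a third vertex, contrary to (iii). Thus $Z_j \neq Z_i$, and (c) shows that $Y$ is hyperbolic.

{\em 2. The diagram $D$ has the same piece.} Suppose that the conclusion fails for infinitely many $m$, and choose an offending $J$ and $D$ for each. By Lemma \ref{l: twist},
\[ |\sigma(J)| \leq 2g(J) \leq c(D)-2g(k_m) \]
is bounded, and hence so is $c(D)+\sigma(D)$. By Lemma \ref{l: finite}, we may pass to a subsequence in which every $D$ comes from a single marked diagram $k'$, with the lengths of all its twist regions tending to infinity.

Apply (d) to both $k$ and $k'$, placing the summand $J$ inside $V$. The filling of $Y$ is a JSJ piece for $k_m \# J$ which contains arbitrarily short geodesics. For large $m$, it is therefore isotopic to the filling of a hyperbolic piece $Y'$ belonging to $k'$. By Mostow rigidity, the two systems of cores are isotopic, since each consists of all the short geodesics. So we may assume that $Y=Y'$. For each $i \in I_0$, we obtain a marked crossing $x_i$ of $k'$ whose trimmed disc $\Delta'_i$ is a meridian disc of $N_i$. It meets $Y$ in a pair of pants and $V$ in two meridian discs. The $x_i$ are distinct, because the $Z_i$ are.

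{\em 3. The discs can be made disjoint.} Replace the knot by the core of $V$. For either system of discs, this only removes local knots from the edges of the associated graph. It preserves the order of the vertices and all linking numbers. After smoothing at $z$ or $x_z$, it removes the same summand from the sum of the two components. So it suffices to compare the two systems on the core.

The pairs of pants $\Delta_j \cap Y$, $j \in I$, and $\Delta'_i \cap Y$, $i \in I_0$, have the same slope on each torus. Once trivial intersections are removed, they meet in curves which are parallel to the boundary in both. As $Y$ contains no essential annulus, an isotopy of the second system removes these too. We extend this isotopy over $V$, preserving its core.

{\em 4. The comparison.} For $i \in I_0$, the discs $\Delta_i$ and $\Delta'_i$ cut $N_i$ into two balls. By (iii), one of them, $B_i$, contains no $\Delta_j$ with $j \in I-\{i\}$. For $j \in I_0-\{i\}$, the connected set $\Delta_j \cup Z_j \cup \Delta'_j$ then misses $B_i$. Hence the balls $B_i$ are disjoint. The knot meets $B_i$ in two arcs which run from one disc to the other, so the two cyclic orders agree.

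The graphs $L$ and $L'$ differ only inside these balls. For $i \neq z$, at most one of two disjoint cycles enters $B_i$, so the difference there does not affect their linking number. In $B_z$, the two smoothings amount to adding a negative half twist at one end or the other of the same two-string tangle. If both cycles enter $B_z$, then the signed count of crossings between them is the same in either case. Finally, in either case the sum of the two components is the sum of the knots tied in the four arcs into which $\del B_z$ cuts the knot. Thus the conclusion holds after all, a contradiction. \qed

\section{A weighted graph.}\label{s: graph}

\subsection{A narrowing tube.}
Fix $n \geq 2$ and set $\nu=5n+1$. Let $G$ have vertices $1,\dots,\nu$, with $i<j$ joined by an edge when $j-i \in \{1,4,5\}$. It embeds in $S^2$. Begin with the pentagon $1,\dots,5$, and choose one side of it. Then place each $j \geq 6$ in the current pentagonal face $j-5,\dots,j-1$, and join it to the consecutive vertices $j-1,j-5,j-4$.

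Give the edge $e=\{i,j\}$, $i<j$, the length
\[ \ell(e)=1 \ \text{ if } j-i=5, \qquad \ell(e)=2+1/j \ \text{ otherwise}. \]
The original pentagon has length less than $12$. The path $\gamma=(1,6,11,\dots,\nu)$ is the shortest one from $1$ to $\nu$, and it has length $n$.

For $j \geq 6$, the unique shortest path from $j-1$ to $j-4$ passes through $j$ and has length $4+2/j$. Indeed, reduction modulo $5$ shows that any path between them has at least two edges of length greater than $2$. So a path with three or more edges has length greater than $5$. The only other path with two edges passes through $j-5$, and it is longer.

We add sets of vertices, and sets of edges, modulo $2$. For an even set $x$ of vertices, let $\|x\|$ be the least length of a set of edges with boundary $x$. This satisfies the triangle inequality.

\subsection{Routes.}
Introduce five {\em terminal stations} $1,\dots,5$, and two {\em deep stations} $j'$, $j''$ for each $j \geq 6$. Write $|s|$ for the vertex underlying a station $s$, and set $j'=j''=j$ for $j \leq 5$. Order the deep stations by
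\[ 6'<7'<\dots<\nu'<\nu''<\dots<7''<6''. \]
A {\em route} is a finite sequence of stations which begins and ends with $1$ and whose deep stations occur in increasing order. Its {\em steps} are its consecutive pairs. Two routes play a special part:
\[ \omega_* = (1,6',\dots,\nu',\nu'',\dots,6'',1), \qquad \omega_\dagger=(1,\nu',1). \]
A {\em labeling} $\phi$ assigns an odd set of vertices to each station, with $\phi(j)=\{j\}$ for $j \leq 5$. The {\em standard} labeling is $\phi_0(s)=\{|s|\}$. The {\em cost} of a route is the sum of $\|\phi(s)+\phi(t)\|$ over its steps $(s,t)$. For $j \geq 6$ and $s \in \{j',j''\}$, define the {\em test routes}
\[ (1,(j-1)',s,(j-4)'',1) \quad \text{and} \quad (1,(j-5)',s,(j-5)'',1). \]

\begin{lem}\label{l: routes}
There is a finite family $\Omega$, consisting of $\omega_*$, $\omega_\dagger$, and at least five copies of each test route, whose total cost is minimized by $\phi_0$.
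\end{lem}

\begin{proof}
Suppose that $\phi$ is standard at all stations over vertices less than $j$, and let $|s|=j$. Up to a constant, the first test route for $s$ costs $\|\{j-1\}+\phi(s)\|+\|\phi(s)+\{j-4\}\|$. This is least exactly when $\{j-1\}+\phi(s)$ bounds a subset of the shortest path from $j-1$ to $j-4$. That is, $\phi(s)$ must be one of
\[ \{j-1\}, \quad \{j\}, \quad \{j-4\}, \quad \{j-1,j,j-4\}. \]
Up to a constant, the second test route costs $2\|\{j-5\}+\phi(s)\|$. Among the four possibilities, this is least only for $\{j\}$.

Hence we can list the costs of the test routes as $f_1,\dots,f_q$ with the following property. Let $\Phi_0$ be the finite set of all labelings, and let $\Phi_i$ be the set of minimizers of $f_i$ on $\Phi_{i-1}$. Then $\Phi_q=\{\phi_0\}$. Begin with the cost of $\omega_*$ and $\omega_\dagger$, which $\phi_0$ trivially minimizes on $\Phi_q$. If $\phi_0$ minimizes a function on $\Phi_i$, then it does so on $\Phi_{i-1}$ once we add a large enough multiple of $f_i$. Descending induction completes the proof.
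\end{proof}

Fix such an $\Omega$, and let $\Lambda$ denote its cost under $\phi_0$.

\subsection{A count of crossings.}
Let $H$ be the graph with vertices $1,\dots,5$ and $s^+,s^-$ for each deep station $s$; put $s^\pm=s$ for a terminal. For each step $(s,t)$ of each route in $\Omega$, it has an {\em upper edge} $s^+t^+$ and a {\em lower edge} $s^-t^-$. Let $G^*$ be the planar dual of $G$. Write $e^*$ for the edge dual to $e$, and $v^*$ for the cycle surrounding a vertex $v$.

\begin{lem}\label{l: count}
Consider a diagram of disjoint spatial embeddings of $G^*$ and $H$. We allow their vertices to be drawn out into arcs, provided that no crossing between the two graphs involves such an arc. Suppose that every cycle $Z$ of $H$ satisfies
\begin{equation}\label{e: linking}
\{ v : \lk(Z,v^*) \text{ is odd} \} = \sum_{\text{upper edges } s^+t^+ \text{ of } Z} \big( \{|s|\}+\{|t|\} \big).
\end{equation}
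If $e^*$ crosses $H$ a total of $\kappa_e$ times, then $\sum_e \ell(e)\kappa_e \geq 2\Lambda$.
\end{lem}

\begin{proof}
For an edge $y$ of $H$, let $\xi(y)$ be the set of edges $e$ such that $y$ passes over $e^*$ an odd number of times. The left side of (\ref{e: linking}) equals $\sum_{y \in Z} \del\xi(y)$. Thus $\del\xi$, viewed as a cochain on $H$ with values in the even sets of vertices, is cohomologous to the cochain on the right side. So there is an even set $\psi(x)$ for each vertex $x$ of $H$ such that, for every step,
\begin{align*}
\del\xi(s^+t^+) &= \{|s|\}+\{|t|\}+\psi(s^+)+\psi(t^+), \\
\del\xi(s^-t^-) &= \psi(s^-)+\psi(t^-).
\end{align*}
Set $\phi(s)=\{|s|\}+\psi(s^+)+\psi(s^-)$. This is a labeling, and $\xi(s^+t^+)+\xi(s^-t^-)$ has boundary $\phi(s)+\phi(t)$. By Lemma \ref{l: routes}, the crossings at which $H$ passes over $G^*$ have total weight at least $\Lambda$. The same argument applies to those at which it passes under.
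\end{proof}

\section{The knots.}\label{s: knots}

The construction has two more parameters: a large integer $N$, and an odd integer $m$ which is much larger still. From now on, $O(1)$ denotes a quantity bounded independently of $N$ and $m$; the bound may depend on $n$.

We work in $S^2 \times \R$, project to $S^2$, and call the second coordinate {\em height}. Thicken $G \subset S^2$ into a {\em disc} for each vertex and a {\em band} for each edge. The complementary regions are the {\em faces}.

\subsection{The wall.}\label{ss: wall}
Choose a simple arc $\alpha \subset S^2$, running from disc $\nu$ to disc $1$ and otherwise avoiding the discs, such that
\begin{enumerate}
\item[(W1)] $\alpha$ crosses the band of each edge $e$ a total of $N\ell(e)+O(1)$ times; and
\item[(W2)] an arc running along $\gamma$ from $1$ to $\nu$, above $\alpha$, makes only negative crossings with it, with $O(1)$ exceptions.
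\end{enumerate}
To obtain $\alpha$, note that for $1 \leq i \leq n$ the edges leaving $\{1,\dots,5i\}$ are dual to a circle. These circles may be taken disjoint. Together they cross each band at most once, and each band of $\gamma$ exactly once. Splice $N$ parallel copies of each into a single spiral of the appropriate handedness. Then add zigzags across the bands off $\gamma$ to achieve (W1).

In each face, $\alpha$ meets a collar of the boundary in parallel segments, which we call {\em columns}. Cut the collar at one place, and draw a simple arc in it which sweeps back and forth across all the columns $N^2$ times and then leaves through the cut. Its passages are the {\em rows}, and the rows and columns form a {\em face grid}.

Join these arcs in series into a simple arc $\lambda$ from disc $1$ to the initial point of $\alpha$. Use connecting arcs which lie in the discs and bands and pass through them $O(1)$ times. The order of the faces is immaterial, except for the first. Follow $\alpha$ backwards from disc $1$ to the first column which is not among the four outermost on either side of its grid. This takes $O(1)$ band crossings. Call it the {\em distinguished column}, and let $\lambda$ visit its grid first.

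Finally, make $\alpha$ and $\lambda$ cross once more in disc $1$, at a point $z$ which is the first crossing on $\lambda$ and the last on $\alpha$. Place both arcs near height $0$, make every crossing between them positive, and mark all of these crossings.

\subsection{The webs.}\label{ss: webs}
This part does not depend on $N$. For each station $s$, choose a small square in disc $|s|$. For each route in $\Omega$, draw an oriented arc which begins and ends in disc $1$, visits the squares of its stations in turn, and follows a shortest path of $G$ at each step. Within a square the visiting arcs are parallel and equally oriented, and we again call them {\em columns}. There are at least five in each square.

We make one exception. At a deep station, the arc $\omega_*$ forms a system of {\em rows} instead of a column. That is, it crosses the columns from left to right, returns to the left side, crosses them again a little farther along, and so on. Only the passages from left to right count as rows, and we take more than $3\Lambda+8$ of them. Mark the crossings between rows and columns. We call the result a {\em station grid}.

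Now assign heights. Let each arc climb monotonically from height $1$, through all of its deep stations, to a single maximum at height $2$, and then descend monotonically to height $1$. All routes meet their deep stations in the same order. Hence we can arrange that the two strands at a marked crossing have nearly equal heights and cross positively. They remain monotone when we insert a twist region of length $m$ there, which we now do. The result is the {\em upper web}.

Construct a {\em lower web} in the same way between heights $-1$ and $-2$, again with positive marked crossings. It has its own squares at the deep stations, but it shares the five terminal squares with the upper web.

Next, modify the upper arc $\omega_\dagger$. Put its maximum over disc $\nu$, omit its last step, and let it drop from the maximum to the initial point of $\alpha$ along a vertical segment $\tau$.

Let $S_0 \subset S^2$ be the complement of a small disc around $\tau$. In the ball $S_0 \times [1,2]$, the upper web is a braid closed off by caps at the top, apart from one strand which leaves for $\tau$. It is therefore isotopic, fixing its ends, to a pure braid $\beta$ followed by a standard tangle $T_0$. Here $T_0$ consists of an unknotted arc from disc $1$ to $\tau$, along with one small cap in disc $1$ for each route other than $\omega_\dagger$. The braid $\beta$ is a fixed word into which $m-1$ positive crossings are inserted for each marked crossing. Every inserted crossing involves the climbing strand of $\omega_*$.

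Attach $\beta^{-1}$ to the ends of the upper web, drawing it as a braid diagram in an otherwise empty part of disc $1$. The resulting {\em extended web} is isotopic to $T_0$ for every $m$. The {\em joint} is the point at which the arc $\omega_*$ first passes from $\beta^{-1}$ into the web. Extend the lower web in the same way; its standard tangle consists of caps only.

\subsection{An unknot.}\label{ss: unknot}
Continue $\alpha$ by short disjoint arcs in disc $1$ so as to string together the arcs of the extended lower web and then those of the extended upper web. Respect their orientations, leave out the two arcs $\omega_*$, and take the upper $\omega_\dagger$ last. The segment $\tau$ closes this up into a knot. On replacing the extended webs by their standard tangles, we see a planar arc closed by a single overpass, so this knot is trivial.

To {\em push a finger} along a path is to replace a short piece of the knot by the boundary of a thin ribbon which follows the path and lies flat in the diagram. A finger has an outgoing side, a tip, and a returning side. Carry out the following steps.
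\begin{enumerate}
\item Push a finger from the initial point of $\alpha$ backwards along $\lambda$. Replace its tip by the arc $\omega_*$ of the extended lower web.
\item From the lower joint, push a short finger within disc $1$. Replace its tip by the arc $\omega_*$ of the extended upper web.
\item From the upper joint, push a finger once around the pentagon, through discs $5,4,3,2,1$. Let it form a system of rows in each terminal square, making five more station grids. Choose the crossings of rows with columns to be positive for the returning side, and mark them. Denote the tip of this finger by $f$.
\end{enumerate}
At every marked crossing on a finger, twist the ribbon as a whole with the other strand, keeping the ribbon flat. That strand then makes $m$ positive crossings with the returning side and $m$ negative crossings with the outgoing side.

Call the resulting knot $U$. It is the unknot. To see this, retract the third finger, replace the extended upper web by its standard tangle, retract the second finger, replace the extended lower web likewise, and retract the first finger.

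Let $r$ be the total number of marked crossings. Each accounts for $2m$ crossings of $U$, up to an overall error of $O(1)$; for a deep station, half of them lie in an inverse braid. By (W1), the webs cross $\alpha$ a total of $(2\Lambda-n)N+O(1)$ times, where the term $-n$ comes from the omitted step. The third finger crosses $\alpha$ at most $24N+O(1)$ times. There are $O(1)$ other crossings. Hence our diagram of $U$ has at most
\begin{equation}\label{e: U}
2rm+(2\Lambda-n+24)N+O(1)
\end{equation}
crossings.

\subsection{The lasso.}\label{ss: lasso}
Draw a simple closed curve $\rho$ along the pentagon, passing next to $f$ and crossing $\alpha$ at most $12N+O(1)$ times. Choose it so that the discs $j \geq 6$ lie on one side. On the other side should lie the terminal squares, the inverse braids, the short connecting arcs, the crossing $z$, and the second and third fingers.

The disc on the first side, placed at height $1/2$, meets $U$ in a single point of $\tau$. Thicken it to a ball $B$, and let the tip $f$ enter $B$ at its rim. Then $B$ meets $U$ in a trivial tangle, whose arcs we call $\tau$ and $f$.

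Let $Q$ be the sum of the rational tangles $1/3$ and $-1/3$, that is, two columns of three crossings of opposite handedness placed side by side. Neither of its strands crosses itself. Changing one crossing in the first column gives the rational tangle $2/3$. Identify that tangle with $(B,\tau \cup f)$ in a fixed way, and define $K$ by replacing $\tau \cup f$ with $Q$. One crossing change turns $K$ into $U$.

One strand of $Q$ shares its ends with $\tau$. It is unknotted, so we may isotope it to equal $\tau$. The other strand can then be pushed into a neighborhood of the rim. There it consists of a fixed tangle near $f$ and at most $a$ strands parallel to $\rho$, where $a$ is an absolute constant. In particular, $a$ does not depend on $n$. From (\ref{e: U}) we obtain
\begin{equation}\label{e: upper}
c(K) \leq 2rm+(2\Lambda-n+24+12a)N+O(1).
\end{equation}

Outside $B$ lie two arcs of $U$. Close each by an unknotted arc in $B$ which follows $\gamma$. Let $A$ be the closure of the arc from $f$ to $\tau$, and $A^*$ the closure of the other. Thus $A^*$ consists of the outgoing sides of the fingers, one strand of each inverse braid, and an arc along $\gamma$ from $1$ to $\nu$.

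Deleting those two strands removes all of the inserted crossings from the inverse braids. Hence $A=k_m$ for a marked diagram $k$, independent of $m$, with $r$ marked crossings. Note that the closing arc of $A$ restores the omitted step of $\omega_\dagger$.

The crossings between $A$ and $A^*$ comprise $rm+O(1)$ negative ones due to the marked crossings, $nN+O(1)$ negative ones along $\gamma$ by (W2), and at most $12N+O(1)$ others. Therefore
\begin{equation}\label{e: lk}
2\,|\lk(A,A^*)| \geq rm+(n-12)N-O(1).
\end{equation}

\subsection{The unknotting crossings of $K$.}
Let ${\bf T}(K)$ denote the characteristic family of tori and Conway spheres of a prime knot $K$. It is the quotient of the family of JSJ tori of $\Sigma(K)$. An {\em unknotting arc} is an arc which guides an unknotting crossing change. We use the following part of \cite[Theorem 6.2]{GL}.

\begin{thm}[Gordon--Luecke]\label{t: GL}
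If $u(K)=1$, then one of the following holds.
\begin{enumerate}
\item Every unknotting arc can be isotoped off ${\bf T}(K)$.
\item $K$ has a unique essential Conway sphere, and no unknotting arc is disjoint from it.
\item A sphere of ${\bf T}(K)$ bounds an EM-tangle which contains an unknotting arc for $K$.
\end{enumerate}
\end{thm}

\noindent All we need to know about an EM-tangle is that its branched double-cover has two Seifert pieces: one over the annulus, and one over the disc with two exceptional fibers of coprime orders \cite[Definition 3.3 and the discussion following it]{GL}.

\begin{prop}\label{p: smoothing}
Let $m$ be large, and let $D$ be a diagram of our knot $K$ which contains an unknotting crossing. Then, for some knot $J$,
\[ c(D) \geq c(A \# J)+rm+(n-12)N-O(1). \]
\end{prop}

\begin{proof}
Let $R$ be the tangle outside $B$, and let tildes denote branched double-covers. The knot $A$ is non-trivial by Lemma \ref{l: twist}, so $R$ is not rational. A tangle is rational exactly when its cover is a solid torus \cite{Lick}. Since $U$ is trivial, $\widetilde R$ is therefore the exterior of a non-trivial knot in $S^3$.

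The space $\widetilde Q$ is Seifert fibered over the disc with two exceptional fibers of order $3$, and its fiber has distance $3$ from the meridian of $\widetilde R$. If the outermost piece of a knot exterior is Seifert fibered, then its fiber has distance at most $1$ from the meridian. Hence $\widetilde Q$ is a JSJ piece of $\Sigma(K)$. In particular, $K$ is non-trivial, $u(K)=1$, and $\del B$ belongs to ${\bf T}(K)$.

Since $H_1(\widetilde Q) \cong \Z \oplus \Z/3$, the space $\widetilde Q$ does not embed in $S^3$. Thus no unknotting arc lies outside $B$. In case (3) of Theorem \ref{t: GL}, the EM-tangle would therefore contain $Q$, whereas $\widetilde Q$ is not a piece of its cover. Case (2) fails because $B$ contains an unknotting arc. So case (1) holds, and the given crossing change can be isotoped into $B$.

It turns $Q$ into a tangle whose cover completes $\widetilde R$ to $S^3$. By \cite{GLcomp}, this is the rational tangle $\tau \cup f$. Close up the strands by disjoint arcs in $\del B$ parallel to $\tau$ and $f$. The resulting linking number is $0$ for $\tau \cup f$ and $\pm 1$ for $Q$, so the crossing involves both strands of $Q$. Smoothing it therefore gives a link with one arc of $R$ in each component. One component has the form $A \# J$.

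By the skein relation, the linking number of this link is $\pm a_2(K)$, where $a_2$ is the second Conway coefficient. Hence $c(D) \geq c(A \# J)+2|a_2(K)|$. We can compute $|a_2(K)|$ from the crossing used to define $K$. Its smoothing differs from $A \cup A^*$ by a fixed replacement inside $B$, so $|a_2(K)| = |\lk(A,A^*)|+O(1)$. Now apply (\ref{e: lk}).
\end{proof}

\section{The crossing number of $A$.}\label{s: lower}

Smoothing the marked diagram $k$ at $z$ yields two marked diagrams. One of them, $W$, is formed from $\lambda$ and $\alpha$. It contains the face grids, and all of its self-crossings are marked. The other, $\Gamma$, contains the station grids and has $O(1)$ self-crossings. The only marked crossing between them is $z$.

Let $I$ consist of $z$ and the grid vertices, omitting the first and last row of each grid and the first and last column of each face grid. Define $I_0$ in the same way, but omit four rows or columns at each end instead of one.

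\subsection{Checking the hypotheses.}

\begin{lem}\label{l: hypotheses}
For large $N$, the data $z \in I_0 \subset I$ satisfy the hypotheses of Theorem \ref{t: criterion}.
\end{lem}

\begin{proof}
A face grid is a rectangular piece of the square lattice. In a station grid with $w \geq 5$ columns, number the vertices in order along the arc forming the rows. Then $v$ is joined to $v \pm 1$ and $v \pm w$, so this graph is locally a square lattice as well.

We note also that $\G_I$ contains a cycle in $W$ and a cycle in $\Gamma$ with odd linking number. For the first, go once around disc $1$, using rows of face grids and pieces of $\alpha$. For the second, use upper and lower copies of the step $(2,1)$, joined by rows at the two terminals. There are enough parallel choices for these cycles to avoid $z$ and any two given edges.

(i) A grid vertex $i \in I$ is a corner of two adjacent small squares of the grid, each of which projects to a simple closed curve. One of them uses an incoming and an outgoing edge at $i$, so it passes through $\Delta_i$. For $z$, erase loops from $W$ to obtain a simple cycle. It is planar, since every self-crossing of $W$ is a vertex.

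(ii) Adjacent vertices of $I$ in a grid are joined by three edge-disjoint paths in $\G$. The grids of adjacent faces are joined by many pieces of $\alpha$, and consecutive stations on a test route are joined by at least five arcs. So a sphere meeting $\G$ twice has all the grid vertices of $I$ in $W$ on one side, and likewise for $\Gamma$. The linked cycles show that these are the same side. The arc of the knot on the side of $z$ contains an entire half at $z$, so $z$ lies on this side too.

(iii) A grid vertex $i \in I_0$ is the center of a $5 \times 5$ piece of the square lattice in $\G_I$. In this piece, any two neighbors of $i$ are joined by three edge-disjoint paths avoiding $i$. Hence a splitting at $i$ has all four neighbors on one side, and the segments on the other side end before reaching a vertex.

The halves at $z$ are $W$ and $\Gamma$. The vertices of $I-\{z\}$ in either half remain connected after removing $z$ and one edge. So a splitting at $z$ puts all those in $W$ on one side, and all those in $\Gamma$ on one side. The linked cycles again show that these sides agree.
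\end{proof}

\subsection{The count.}

\begin{prop}\label{p: lower}
If $N$ is large, and $m$ is sufficiently large in terms of $N$, then every knot $J$ satisfies
\[ c(A \# J) \geq rm+2\Lambda N-O(1). \]
\end{prop}

\begin{proof}
Let $D$ be a diagram of $A \# J$. We may assume that $c(D) \leq rm+2\Lambda N$. Apply Theorem \ref{t: criterion}, and let $W'$ and $\Gamma'$ be the components of $L'$ corresponding to the components $W_m$ and $\Gamma_m$ of $L$. We use the correspondence of graphs to speak of rows, columns, and other arcs between vertices of $I_0$ in the diagram of $L'$. There are three kinds of crossings to count.

{\em 1. Self-crossings.} Choose a prime $p$ dividing $m$. By Lemma \ref{l: mu}, the additivity of $\mu_p$, and Lemma \ref{l: twist}, the self-crossings of $W'$ and $\Gamma'$ number at least
\[ \mu_p(W_m)+\mu_p(\Gamma_m) \geq (r-1)m-O(1). \]
The error is independent of $N$, since $W$ has no unmarked crossings and $\Gamma$ has $O(1)$ crossings.

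{\em 2. Crossings due to $z$.} Let $Z_0$ be the cycle in $W_m$ which follows $\lambda$ from $z$ to the point where the fifth row of the first grid meets the distinguished column, and then returns along $\alpha$. It uses five rows and $O(1)$ columns. In our diagram of $L$, it makes $m-1$ positive crossings with $\Gamma_m$, and $O(1)$ others. Linking numbers are preserved, so the corresponding cycle of $W'$ crosses $\Gamma'$ at least $m-O(1)$ times.

{\em 3. The rest.} Let $\kappa$ be the number of crossings between $\Gamma'$ and the edges of $W'$ outside $Z_0$. We have shown that
\begin{equation}\label{e: kappa}
c(D) \geq rm+\kappa-O(1).
\end{equation}
In particular, $\kappa \leq 2\Lambda N+O(1)$.

Each face grid has $N^2$ rows. So in each face we can choose a row, taken between its outermost vertices in $I_0$, which is not used by $Z_0$ and does not cross $\Gamma'$. For each edge $e$ of $G$, there are $N\ell(e)-O(1)$ pieces of $\alpha$ which cross the band of $e$, join the chosen rows on its two sides at vertices of $I_0$, and are not used by $Z_0$. All of these pieces are edge-disjoint. Let $e^*$ be one with the fewest crossings with $\Gamma'$, and call that number $\kappa_e$. Then
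\begin{equation}\label{e: average}
\kappa \geq \sum_e \big(N\ell(e)-O(1)\big)\kappa_e.
\end{equation}
For large $N$, this gives $\sum_e \kappa_e \leq 3\Lambda$. The chosen rows and the arcs $e^*$ form a copy of $G^*$ in $W'$.

Each station grid has more than $3\Lambda$ rows with vertices in $I_0$. So in each we can choose one which crosses no $e^*$. These rows, together with the portions of the routes running between them, form a copy of $H$ in $\Gamma'$. Here the last step of the upper $\omega_\dagger$ follows the closing arc of $A$, and then the returning side of the third finger as far as the chosen row of terminal $1$.

We verify (\ref{e: linking}) in our own diagram of $L$. There the lower edges pass under $W_m$. An upper edge passes over $e^*$ once for each edge $e$ in a shortest path between its stations, and there are no other crossings between the two graphs. So (\ref{e: linking}) holds in $L$, and hence in $L'$. Lemma \ref{l: count} now gives $\sum_e \ell(e)\kappa_e \geq 2\Lambda$. Since $\sum_e \kappa_e \leq 3\Lambda$, inequality (\ref{e: average}) yields $\kappa \geq 2\Lambda N-O(1)$, and (\ref{e: kappa}) completes the proof.
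\end{proof}

\subsection{Proof of Theorem \ref{thm: main}.}
Take $n=6a+19$, where $a$ is the absolute constant of Subsection \ref{ss: lasso}. Let $N$ be large, and let $m$ be sufficiently large in terms of $N$. We saw in the proof of Proposition \ref{p: smoothing} that $u(K)=1$. If a diagram $D$ of $K$ contains an unknotting crossing, then Propositions \ref{p: smoothing} and \ref{p: lower} give
\[ c(D) \geq 2rm+(2\Lambda+n-12)N-O(1). \]
Subtracting (\ref{e: upper}), we obtain
\[ c(D)-c(K) \geq (2n-36-12a)N-O(1) = 2N-O(1). \]
This exceeds $d$ once $N$ is large enough. \qed

\section{Conclusion.}\label{s: conc}

The knots constructed here are very large. We do not determine their crossing numbers, and the proof of Theorem \ref{t: criterion} gives no explicit value for $m$. It would be interesting to find a small knot which displays the same mechanism.

For a knot $K$ with $u(K)=1$, let $c_u(K)$ be the least number of crossings in a diagram of $K$ containing an unknotting crossing. Theorem \ref{thm: main} shows that $c_u(K)-c(K)$ is unbounded, but the gap we establish is tiny in comparison with $c(K)$.

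\begin{q}
Is the ratio $c_u(K)/c(K)$ bounded?
\end{q}

Our diagrams contain long overpasses, and so they are far from alternating. This leaves room to extend McCoy's theorem.

\begin{q}
Does Conjecture \ref{conj: Kohn} hold for adequate knots?
\end{q}

\begin{thebibliography}{99}

\bibitem{Adams} C. Adams. Augmented alternating link complements are hyperbolic. In {\em Low-dimensional topology and Kleinian groups}, London Math. Soc. Lecture Note Ser. 112 (1986) 115--130.

\bibitem{BDL} S. Baader, P. Dehornoy, and L. Liechti. Signature and concordance of positive knots. {\tt arXiv:1503.01946}.

\bibitem{BM} K. L. Baker and K. Motegi. The stable crossing number of a twist family of knots and the satellite crossing number conjecture. {\tt arXiv:2404.05308}.

\bibitem{Bleiler} S. A. Bleiler. A note on unknotting number. {\em Math. Proc. Cambridge Philos. Soc.} 96 (1984) 469--471.

\bibitem{BH} M. Brittenham and S. Hermiller. A counterexample to the Bernhard--Jablan unknotting conjecture. {\tt arXiv:1705.05985}.

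\bibitem{Cromwell} P. R. Cromwell. Homogeneous links. {\em J. London Math. Soc.} (2) 39 (1989) 535--552.

\bibitem{GLcomp} C. McA. Gordon and J. Luecke. Knots are determined by their complements. {\em J. Amer. Math. Soc.} 2 (1989) 371--415.

\bibitem{GL} C. McA. Gordon and J. Luecke. Knots with unknotting number 1 and essential Conway spheres. {\em Algebr. Geom. Topol.} 6 (2006) 2051--2116.

\bibitem{Greene} J. Greene. On closed 3-braids with unknotting number one. {\tt arXiv:0902.1573}.

\bibitem{KM} T. Kanenobu and H. Murakami. Two-bridge knots with unknotting number one. {\em Proc. Amer. Math. Soc.} 98 (1986) 499--502.

\bibitem{Kohn} P. Kohn. Two-bridge links with unlinking number one. {\em Proc. Amer. Math. Soc.} 113 (1991) 1135--1147.

\bibitem{Krebes} D. A. Krebes. An obstruction to embedding 4-tangles in links. {\em J. Knot Theory Ramifications} 8 (1999) 321--352.

\bibitem{Lee} S.-J. Lee. Computation of unknotting numbers: which knot breaks the Bernhard--Jablan Conjecture. {\tt arXiv:2609.09861}.

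\bibitem{Lick} W. B. R. Lickorish. Prime knots and tangles. {\em Trans. Amer. Math. Soc.} 267 (1981) 321--332.

\bibitem{McCoy} D. McCoy. Alternating knots with unknotting number one. {\em Adv. Math.} 305 (2017) 757--802.

\bibitem{dMSS} A. de Mesmay, M. Schaefer, and E. Sedgwick. Link crossing number is NP-hard. {\em J. Knot Theory Ramifications} 29 (2020).

\bibitem{Murasugi} K. Murasugi. {\em On closed 3-braids.} Mem. Amer. Math. Soc. 151 (1974).

\bibitem{Nakanishi} Y. Nakanishi. Unknotting numbers and knot diagrams with the minimum crossings. {\em Math. Sem. Notes Kobe Univ.} 11 (1983) 257--258.

\bibitem{Stoim} A. Stoimenow. Some examples related to 4-genera, unknotting numbers and knot polynomials. {\em J. London Math. Soc.} (2) 63 (2001) 487--500.

\bibitem{Thurston} W. P. Thurston. {\em The geometry and topology of three-manifolds.} Lecture notes, Princeton University (1979).

\bibitem{Yamada} S. Yamada. The minimal number of Seifert circles equals the braid index of a link. {\em Invent. Math.} 89 (1987) 347--356.

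\end{thebibliography}
\end{document}
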